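# Sharp stability of the ball for polyharmonic eigenvalues of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the first eigenvalue of $(-\Delta)^m u=\lambda(-\Delta)^k u$ with clamped boundary conditions, at fixed volume. For all integers $0\le k<m$ and every dimension $d\ge2$, the ball is a strict minimiser among all measurable sets close to it in measure, and the deficit controls the square of the Fraenkel asymmetry. No regularity, topological or sign assumption is made. The proof rests on an exact identity for the deficit and uses neither symmetrisation nor free boundary regularity. We then remove the closeness assumption when $k=0$ and $d>2m$, and for the buckling load when $d\ge10$. With recent work in low dimension, this gives sharp quantitative forms of Rayleigh's conjecture for all $d\ge4$ and of the Pólya–Szegő conjecture for all $d\ge2$.

## 1. Introduction

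Fix integers $d\ge2$ and $0\le k<m$. Write $\nabla^ju$ for the tensor of all derivatives of order $j$, and $\|u\|_j^2=\int_{\mathbb R^d}|\nabla^ju|^2$. For a measurable set $\Omega\subset\mathbb R^d$ of finite positive measure, put

$$
\mathcal H^m(\Omega)=\{u\in H^m(\mathbb R^d):u=0\text{ a.e. outside }\Omega\},\qquad
\lambda(\Omega)=\inf_{0\ne u\in\mathcal H^m(\Omega)}\frac{\|u\|_m^2}{\|u\|_k^2}.
$$

If $\Omega$ is open then $H_0^m(\Omega)\subset\mathcal H^m(\Omega)$, with equality for balls. Every lower bound below therefore also holds for the usual first eigenvalue of $(-\Delta)^mu=\lambda(-\Delta)^ku$ in $H^m_0(\Omega)$. The pairs $(m,k)=(1,0),(2,0),(2,1)$ correspond to the membrane, the vibrating clamped plate and the buckling load.

Let $B$ be the unit ball and $\lambda_B=\lambda(B)$. By scaling we may assume $|\Omega|=|B|$. The Fraenkel asymmetry is $\mathcal A(\Omega)=\inf_a|\Omega\triangle(B+a)|/|B|$. The conjectures of Rayleigh and of Pólya and Szegő are contained in the following statement.

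**Conjecture.** There is $c=c(m,k,d)>0$ such that, whenever $|\Omega|=|B|$,

$$
\lambda(\Omega)\ge\lambda_B+c\,\mathcal A(\Omega)^2. \tag{1}
$$

We summarise what is known. For the membrane, (1) is the theorem of Brasco, De Philippis and Velichkov [BDV]; see [AKN, GMR] for refinements. Their proof uses a selection principle and the regularity theory of free boundaries to reduce to smooth perturbations of the ball. No comparable theory is available in higher order.

For the vibrating plate, the inequality $\lambda(\Omega)\ge\lambda_B$ was proved by Nadirashvili [N] for $d=2$ and by Ashbaugh and Benguria [AB] for $d=2,3$. Their two-ball method fails for $d\ge4$ [AL]. Leylekian [L1] treated $4\le d\le9$, assuming that there is a $C^4$ optimal shape whose eigenfunction has no intermediate critical value. Tang and Zhang [TZ] recently introduced a calibration comparing the planar buckling load with the membrane eigenvalue. It was extended to the vibrating plate for $d=4,5$ [S, DSZ1] and to buckling for $d\le47$ [DSZ2]. In those dimensions it gives (1) by way of [BDV], but it fails for the plate when $d=6$ and for buckling when $d\ge48$. The earlier local results concern smooth shapes; see [Mo], [GGS, Theorem 6.29] and [L1, Section 7]. For $m\ge3$, the ball is a critical shape [BL], and optimal shapes exist when $k=0$ and $d\le4m$ [L2].

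Our main result has no restriction on the order or the dimension.

**Theorem 1.** *Let $d\ge2$ and $0\le k<m$. There are $\delta,c>0$ such that (1) holds for every measurable set $\Omega$ with $|\Omega|=|B|$ and $\mathcal A(\Omega)\le\delta$. The exponent $2$ cannot be lowered.*

Closeness is required only in measure. The set may have holes, long tentacles or infinitely many components, and its eigenfunction may change sign. In high dimension, closeness is not needed at all.

**Theorem 2.** *Inequality (1) holds for every measurable set with $|\Omega|=|B|$ in each of the following cases:*

*(a) $k=0$, $m\ge2$ and $d\ge2m+1$;*

*(b) $m=2$, $k=1$ and $d\ge10$.*

**Corollary 3.** *On open sets, and with the usual space $H_0^2(\Omega)$, inequality (1) holds for the vibrating clamped plate in every dimension $d\ge4$, and for the buckling load in every dimension $d\ge2$.*

**Remark.** We do not prove the Conjecture in full. For instance, when $k=0$, $m\ge3$ and $d\le2m$, we obtain only Theorem 1.

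Section 2 studies the second variation at the ball. Section 3 gives an exact formula for the deficit of an arbitrary function, obtained by completing a square in the derivative $\partial_r^mu$. In Section 4 we show that rough perturbations produce the same second variation as smooth ones. This step replaces regularity theory. Sections 5 and 6 identify the global minimisers in the cases of Theorem 2, and Section 7 concludes.

Some ideas come from elsewhere. The weighted asymmetry in Section 4 is a truncation of that of [BDV]. The passage from local to global stability by compactness follows Bianchi and Egnell [BE]. Summing second variations over the conformal fields of a sphere is the device of Lawson and Simons [LS] and Xin [X], and a related centring argument appears in [FL].

We write $x=r\theta$, with $\theta$ in the unit sphere $S$. We often use that if $u\in\mathcal H^m(\Omega)$, then $\nabla^ju=0$ a.e. outside $\Omega$ for every $j\le m$.

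## 2. The ball and its second variation

Let $D=r^{-1}\partial_r$. Throughout, $H$ is a homogeneous harmonic polynomial of degree $\ell$ with $\int_SH^2=1$. For $Hf(r)\in C_c^\infty(\mathbb R^d)$,

$$
\|Hf\|_j^2=\int_0^\infty(D^jf)^2\,r^{d+2\ell+2j-1}\,dr. \tag{2}
$$

Indeed, put $\Delta_n=\partial_r^2+\frac{n-1}r\partial_r$. Then $\Delta(Hf)=H\Delta_{d+2\ell}f$ and $D\Delta_n=\Delta_{n+2}D$, and $-\int f_1\,\Delta_nf_2\,r^{n-1}=\int Df_1\,Df_2\,r^{n+1}$. Iterating gives (2), which extends by density to $H_0^j(B)$.

Put $p=m-k$. To $\phi=Hf\in H_0^m(B)$ we associate $\gamma=r^{\ell+m+(d-1)/2}(-D)^mf$. By (2) this is an isometry into $L^2(0,1)$. It is onto, because for $\gamma\in C_c^\infty(0,1)$ the corresponding $f$ is a polynomial in $r^2$ near $0$. Integrating $p$ times from $r=1$ gives $r^{\ell+k+(d-1)/2}(-D)^kf=T_\ell\gamma$, where

$$
T_\ell\gamma(r)=\frac{2^{1-p}}{(p-1)!}\int_r^1\Big(\frac r\rho\Big)^{\ell+k+\frac{d-1}2}(\rho^2-r^2)^{p-1}\rho^{1-p}\,\gamma(\rho)\,d\rho. \tag{3}
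$$

Thus $\|\phi\|_m=\|\gamma\|$ and $\|\phi\|_k=\|T_\ell\gamma\|$, with norms on the right in $L^2(0,1)$.

The kernel in (3) is bounded, positive for $r<\rho$, and strictly decreasing in $\ell$. By the Perron–Frobenius theorem applied to $T_0^*T_0$, the eigenvalue $\lambda_B=\|T_0\|^{-2}$ is simple, and

$$
\lambda_B\|T_\ell\|^2<1\qquad(\ell\ge1). \tag{4}
$$

Fix an eigenfunction $U$ whose $\gamma$ is positive. It is radial, positive in $B$ and smooth on $\overline B$, and we extend it by zero. Since $\gamma=\lambda_BT_0^*T_0\gamma$ is also positive at $r=1$, we may define

$$
\sigma=U^{(m)}(1^-)\ne0,\qquad \beta=U^{(m+1)}(1^-)/\sigma .
$$

Let $\mathcal N=\operatorname{span}\{U,\partial_1U,\dots,\partial_dU\}$. For $\psi\in H^m(B)\cap H_0^{m-1}(B)$ set

$$
Q(\psi)=\int_B|\nabla^m\psi|^2-\lambda_B\int_B|\nabla^k\psi|^2-\beta\int_S(\partial_r^{m-1}\psi)^2 .
$$

**Lemma 4.** *If $\int_S\partial_r^{m-1}\psi=0$, then $Q(\psi)\ge0$, and equality implies $\psi\in\mathcal N$.*

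*Proof.* We first check that $Q(\partial_iU)=0$. Green's formula gives

$$
\sum_i\int_B|\nabla^m\partial_iU|^2=\int_S\nabla^mU\cdot\partial_r\nabla^mU-\int_B\nabla^mU\cdot\nabla^m\Delta U .
$$

On $S$ we have $\nabla^mU=\sigma\theta^{\otimes m}$, so the boundary term is $\beta\sigma^2|S|$. By the equation, the last integral equals $-\lambda_B\|U\|_{k+1}^2$. Since $\partial_r^{m-1}\partial_iU=\sigma\theta_i$ on $S$, we obtain $\sum_iQ(\partial_iU)=0$. The summands are equal by symmetry.

The form $Q$ splits over spherical harmonics. The radial component of $\psi$ lies in $H_0^m(B)$ by hypothesis, so it is handled by the simplicity of $\lambda_B$.

For $\ell\ge1$, put $e=H(1-r^2)^{m-1}$. A component of degree $\ell$ can be written $ae+\phi$ with $a\in\mathbb R$ and $\phi=Hf\in H_0^m(B)$. Since $\Delta^me=0$, we have $\int_B\nabla^me\cdot\nabla^m\phi=0$, and Green's formula gives

$$
\int_B|\nabla^me|^2=\int_S\partial_r^{m-1}e\,\partial_r^me=Nm\Big(\ell+\frac{m-1}2\Big),\qquad N=\int_S(\partial_r^{m-1}e)^2=\big(2^{m-1}(m-1)!\big)^2 .
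$$

The function $e_\ell=r^{\ell+k+(d-1)/2}(-D)^k(1-r^2)^{m-1}$ is nonnegative on $(0,1)$ and decreases with $\ell$. By (2) with $j=k\le m-1$,

$$
Q(ae+\phi)=q_\ell(a,\gamma):=N\Big(m\ell+\frac{m(m-1)}2-\beta\Big)a^2+\|\gamma\|^2-\lambda_B\|ae_\ell+T_\ell\gamma\|^2 .
$$

By (4), $q_1(a,\cdot)$ is strictly convex. The function $\partial_iU$ has $\ell=1$ and $a\ne0$. It solves the eigenvalue equation in $B$, so it minimises $q_1(a,\cdot)$, and the minimum is $0$. By homogeneity, $q_1\ge0$, with equality only on multiples of $\partial_iU$.

For $\ell\ge2$, the monotonicity of $e_\ell$ and $T_\ell$ gives

$$
q_\ell(a,\gamma)\ge q_1(|a|,|\gamma|)+Nm(\ell-1)a^2 .
$$

This is positive if $a\ne0$. If $a=0$ and $\gamma\ne0$, then $q_\ell>0$ by (4). ∎

## 3. An exact identity for the deficit

Define

$$
E(u,v)=\int\big(\nabla^mu\cdot\nabla^mv-\lambda_B\nabla^ku\cdot\nabla^kv\big),\qquad E(u)=E(u,u).
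$$

We decompose orthogonally $\nabla^mu=(\partial_r^mu)\,\theta^{\otimes m}+\mathcal Ru$. If $u$ is radial, $\mathcal Ru$ involves only $u',\dots,u^{(m-1)}$.

**Lemma 5.** *There are bounded, compactly supported radial functions $\Phi$ and $h$ with the following properties. The function $\Phi$ equals $U^{(m)}$ on $[0,1)$, is smooth on $[1,\infty)$, and is $C^1$ across $r=1$, so that $\Phi(1)=\sigma$ and $\Phi'(1)=\beta\sigma$. The support of $h$ lies in $\{r>1\}$. For all $v\in H^m(\mathbb R^d)$,*

$$
E(U,v)=-\int_{r>1}\Phi\,\partial_r^mv+\int hv .
$$

*Proof.* The number $E(U,v)$ depends only on the spherical mean $\bar v$, and it vanishes if $\bar v|_B\in H_0^m(B)$. Hence $E(U,v)=|S|\sum_{j<m}b_j\bar v^{(j)}(1)$ for some constants $b_j$.

Put $P=r^{d-1}U^{(m)}$. If $\bar v$ vanishes near $0$, then

$$
E(U,v)=|S|\int_0^1\Big(P\bar v^{(m)}+\sum_{j<m}a_j\bar v^{(j)}\Big)dr .
$$

Here each $a_j$ is a linear combination of $U,\dots,U^{(m-1)}$ with coefficients smooth on $(0,1]$, so $a_j(1)=0$. Integrating by parts gives $b_{m-1}=P(1)$ and, if $m\ge2$, $b_{m-2}=-P'(1)$. If $m=1$, the equation reads $P'=a_0$, so $P'(1)=0$.

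Let $\Pi$ be the polynomial of degree less than $m$ with $(-1)^j\Pi^{(j)}(1)=b_{m-1-j}$ for $j<m$. In all cases $\Pi(1)=P(1)$ and $\Pi'(1)=P'(1)$. For $r\ge1$ set $\Phi=r^{1-d}\zeta\Pi$, where $\zeta$ is a smooth compactly supported cutoff equal to $1$ near $r=1$. Integrating by parts $m$ times gives the formula, with $h=(-1)^mr^{1-d}(\zeta\Pi)^{(m)}\mathbf 1_{r>1}$. ∎

Given $\Omega$ with $|\Omega|=|B|$ and $u\in\mathcal H^m(\Omega)$, we put

$$
\phi=u-U,\qquad \chi=\mathbf 1_\Omega-\mathbf 1_B,\qquad g=\partial_r^m\phi-\Phi\chi .
$$

Then $g=0$ a.e. outside $\Omega$, and $(r-1)\chi\ge0$.

**Proposition 6.** *We have*

$$
E(u)=\int\big(g^2+|\mathcal R\phi|^2\big)-\lambda_B\|\phi\|_k^2+\int(\sigma^2-\Phi^2)\chi+2\int h\phi. \tag{5}
$$

*Proof.* Since $E(U)=0$, we have $E(u)=E(\phi)+2E(U,\phi)$. The function $\partial_r^m\phi$ equals $g$ on $B\cap\Omega$, $-\Phi$ on $B\setminus\Omega$, $g+\Phi$ on $\Omega\setminus B$, and $0$ elsewhere. Therefore

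$$
\int(\partial_r^m\phi)^2-2\int_{r>1}\Phi\,\partial_r^m\phi=\int g^2-\int\Phi^2\chi .
$$

Now use Lemma 5 and $\int\chi=0$. ∎

## 4. Coercivity near the ball

We measure the perturbation by

$$
\alpha=\int|\chi|\min(|r-1|,1),\qquad
\varepsilon^2=\int\big(g^2+|\mathcal R\phi|^2\big)+\|\phi\|_{H^{m-1}}^2+\alpha .
$$

For $0<\eta\le1$ we have $|\Omega\triangle B|\le C\eta+\alpha/\eta$. Optimising in $\eta$ gives

$$
|\Omega\triangle B|^2\le C\alpha. \tag{6}
$$

**Proposition 7.** *There are $\delta_0,c_0>0$ such that $E(u)\ge c_0\varepsilon^2$ whenever $\phi$ is orthogonal to $\mathcal N$ in $L^2$ and $\|\phi\|_{H^m}+|\Omega\triangle B|\le\delta_0$.*

*Proof.* Suppose not. Then there is a sequence of pairs $(\Omega,u)$, whose index we omit, with

$$
\phi\perp\mathcal N,\qquad\|\phi\|_{H^m}+|\Omega\triangle B|\to0,\qquad\varepsilon>0,\qquad\limsup E(u)/\varepsilon^2\le0 .
$$

In particular $\varepsilon\to0$. Below, $\eta\in(0,1/4)$ is a parameter. Constants $C$ do not depend on $\eta$, while constants $C_\eta$ may. The symbol $o(\cdot)$ refers to the sequence, with $\eta$ fixed. Put $y=\partial_r^{m-1}\phi$. On almost every ray, $y$ is locally absolutely continuous and

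$$
y'=g+\Phi\chi. \tag{7}
$$

**Step 1. Compactness.** The set $(\Omega\triangle B)\cap\{|r-1|>\eta\}$ has measure at most $\varepsilon^2/\eta$. Hence

$$
\|\phi\|_{H^m(\{|r-1|>\eta\})}\le C_\eta\varepsilon. \tag{8}
$$

Fix a Sobolev exponent $q>2$, so that $H^1\subset L^q$. Outside $B$, the function $\phi$ and its derivatives vanish off $\Omega\setminus B$, whose measure tends to $0$. By (8) and Hölder's inequality,

$$
\|\phi\|_{H^{m-1}(\{r>1+\eta\})}=o(\varepsilon). \tag{9}
$$

On $B_{1-\eta}\setminus\Omega$ we have $|\phi|=U\ge1/C_\eta$. So

$$
|B_{1-\eta}\setminus\Omega|\le C_\eta\|\phi\|^q_{L^q(B_{1-\eta})}\le C_\eta\varepsilon^q=o(\varepsilon^2). \tag{10}
$$

Near the sphere we use the elementary bound $\big(\int_{1/2}^2|\chi|\,dr\big)^2\le4\int_{1/2}^2|\chi||r-1|\,dr$ on each ray. Since $|\nabla^m\phi|\le|g|+|\mathcal R\phi|+C|\chi|$, it gives

$$
\int_S\sup_{1/2<r<2}|\nabla^j\phi(r\theta)|^2\,d\theta\le C\varepsilon^2\qquad(j\le m-1).
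$$

Consequently

$$
\|\phi\|^2_{H^{m-1}(\{|r-1|<\eta\})}\le C\eta\,\varepsilon^2. \tag{11}
$$

By (8), (9), (11) and Rellich's theorem, along a subsequence $\phi/\varepsilon\to\psi$ strongly in $H^{m-1}(\mathbb R^d)$ and weakly in each $H^m(B_{1-\eta})$. The limit vanishes outside $B$ and is orthogonal to $\mathcal N$. By (10), the bounded sequences $g/\varepsilon$ and $\mathcal R\phi/\varepsilon$ converge weakly in $L^2(B)$ to $\partial_r^m\psi$ and $\mathcal R\psi$. Thus $\psi\in H^m(B)\cap H_0^{m-1}(B)$.

Write $Y=\partial_r^{m-1}\psi$, and let $Y(1)$ be its trace on $S$ from inside. Fix a smooth radial cutoff $0\le\omega\le1$, equal to $1$ for $|r-1|\le\eta$ and supported in $|r-1|<2\eta$.

**Step 2. The volume constraint.** By (7),

$$
\iint\Phi\chi\omega\,dr\,d\theta=-\iint(y\omega'+g\omega)\,dr\,d\theta .
$$

We have $|r^{1-d}\Phi\omega-\sigma|\le C_\eta\min(|r-1|,1)$ and $\int\chi=0$, so the left side is at most $C_\eta\varepsilon^2$ in modulus. Also $\int_{r>1}|g|\le\varepsilon|\Omega\setminus B|^{1/2}=o(\varepsilon)$. Dividing by $\varepsilon$ and passing to the limit gives

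$$
0=\int_S\int_0^1(Y\omega)'\,dr\,d\theta=\int_SY(1). \tag{12}
$$

**Step 3. The boundary layer.** Let $W(r)=\int_1^r\Phi$ and $Z=W\mathbf 1_{r>1}$. On $B\setminus\Omega$ we have $y=-\partial_r^{m-1}U=-W$. Outside $B\cup\Omega$ we have $y=0$. Using these two facts and (7), one checks separately for $r<1$ and $r>1$ that

$$
(y^2-2yZ)'=2(y-Z)g-2W\Phi\chi .
$$

Multiplying by $\omega$ and integrating,

$$
2\iint W\Phi\chi\omega\,dr\,d\theta=\iint\big(2yg\omega+y^2\omega'\big)\,dr\,d\theta-2\iint Z\,(g\omega+y\omega')\,dr\,d\theta. \tag{13}
$$

The sequence $y/\varepsilon$ converges strongly and $g/\varepsilon$ converges weakly. So the first integral on the right, divided by $\varepsilon^2$, tends to

$$
\int_S\int_0^1(Y^2\omega)'\,dr\,d\theta=\int_SY(1)^2 .
$$

In the second integral only $\Omega\cap\{1<r<1+2\eta\}$ contributes. On that set the integral of $Z^2$ is at most $C\eta\alpha$. Since $\|y\|_{L^2(r>1)}=o(\varepsilon)$, the second integral is bounded in modulus by $C\sqrt\eta\,\varepsilon^2+o(\varepsilon^2)$.

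On the support of $\omega$ we have $r^{1-d}W\Phi=\sigma^2(r-1)+O(\eta|r-1|)$. Therefore (13) gives

$$
\frac{2\sigma^2}{\varepsilon^2}\int|r-1|\,|\chi|\,\omega=\int_SY(1)^2+O(\sqrt\eta)+o(1). \tag{14}
$$

As $\sigma^2-\Phi^2=-2\beta\sigma^2(r-1)+O((r-1)^2)$, it follows that

$$
\frac1{\varepsilon^2}\int(\sigma^2-\Phi^2)\chi\omega=-\beta\int_SY(1)^2+O(\sqrt\eta)+o(1). \tag{15}
$$

**Step 4. Away from the layer.** By (10), the region $r<1$ contributes $o(\varepsilon^2)$ to $\int(\sigma^2-\Phi^2)\chi(1-\omega)$.

Put $\tilde\omega=(1-\omega)\mathbf 1_{r>1}$, which is smooth. For $r>1$ we have $\chi=\mathbf 1_\Omega$ and

$$
g^2+(\sigma^2-\Phi^2)\chi=(\partial_r^mu)^2+\sigma^2\chi-2\Phi\,\partial_r^mu .
$$

One integration by parts and (9) give

$$
\Big|\int\tilde\omega\,\Phi\,\partial_r^mu\Big|\le C_\eta\int_{r>1+\eta}|y|\le C_\eta\,|\Omega\setminus B_{1+\eta}|^{1/2}\,o(\varepsilon)=o(\varepsilon^2).
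$$

In the same way $\int h\phi=o(\varepsilon^2)$. Since $g^2\le2(\partial_r^mu)^2+C\chi$ for $r>1$, there is $\kappa\in(0,1]$, independent of $\eta$, such that

$$
\int\tilde\omega\big(g^2+(\sigma^2-\Phi^2)\chi\big)\ge\kappa\int\tilde\omega\,(g^2+\chi)-o(\varepsilon^2). \tag{16}
$$

**Step 5. Conclusion.** Inserting (15) and (16) in (5) gives

$$
\begin{aligned}
\frac{E(u)}{\varepsilon^2}\ge{}&\frac1{\varepsilon^2}\int_B\big(g^2+|\mathcal R\phi|^2\big)+\frac\kappa{\varepsilon^2}\int_{r>1}\big(g^2+|\mathcal R\phi|^2+\tilde\omega\chi\big)\\
&-\lambda_B\|\psi\|_k^2-\beta\int_SY(1)^2-C\sqrt\eta-o(1).
\end{aligned} \tag{17}
$$

By weak lower semicontinuity, $Q(\psi)\le C\sqrt\eta$ for every $\eta$. Hence $Q(\psi)\le0$. By (12) and Lemma 4, $\psi\in\mathcal N$, so $\psi=0$ by orthogonality.

Now (17) gives

$$
\int\big(g^2+|\mathcal R\phi|^2+\tilde\omega\chi\big)\le\big(C\sqrt\eta+o(1)\big)\varepsilon^2 .
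$$

With (10) and (14), this yields the same bound for $\alpha$. Finally $\|\phi\|_{H^{m-1}}=o(\varepsilon)$. Summing these bounds, $1\le C\sqrt\eta+o(1)$, which is false for small $\eta$. ∎

## 5. Radial symmetry of optimal functions

Let $\lambda_*=\inf\{\lambda(\Omega):|\Omega|=|B|\}$. By scaling, every nonzero $v\in H^m(\mathbb R^d)$ with $|\{v\ne0\}|<\infty$ satisfies

$$
\|v\|_m^2\ge\lambda_*\Big(\frac{|B|}{|\{v\ne0\}|}\Big)^{2p/d}\|v\|_k^2. \tag{18}
$$

We call $u\neq0$ *optimal* if $|\{u\ne0\}|=|B|$ and equality holds in (18). Optimal functions exist by Lemma 10 in Appendix A.

**Proposition 8.** *In cases (a) and (b) of Theorem 2, every optimal function is radial about some point.*

*Proof.* Let $A=\{u\ne0\}$. The function $a\mapsto\int_A(|x-a|-|x|)\,dx$ is convex, $C^1$ and coercive. After a translation it is minimal at $0$, so

$$
\int_A\theta\,dx=0. \tag{19}
$$

Let $X_i=\nabla_S\theta_i\cdot\nabla_S$, for $1\le i\le d$. These vector fields on $S$ satisfy $\sum_iX_i^2=\Delta_S$ and $\operatorname{div}_SX_i=-(d-1)\theta_i$. Let $\Psi_t^i$ be their flows, and put $u_t^i(r\theta)=u(r\Psi_t^i\theta)$.

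Since $d>2m$, Hardy's inequality gives $\|r^{l-j}\nabla^lu\|_0\le C\|u\|_j$ for $0\le l\le j\le m$, and $C_c^\infty(\mathbb R^d\setminus\{0\})$ is dense in $H^m$. After a change of variables, $\|u_t^i\|_j^2$ is a quadratic form in the functions $r^{l-j}\nabla^lu$, with coefficients smooth in $(t,\theta)$. It is therefore smooth in $t$, and

$$
\mathcal S_j(u)=\frac12\sum_i\frac{d^2}{dt^2}\Big|_{t=0}\|u_t^i\|_j^2
$$

is a continuous, rotation invariant quadratic form on $H^m$.

The volume $V_i(t)=|\{u_t^i\ne0\}|$ is the integral over $A$ of a smooth Jacobian $J_t^i(\theta)$. At $t=0$ we have $\partial_tJ^i_t=(d-1)\theta_i$. We also have $\sum_i\partial_t^2J^i_t=0$ there, because $\int_S\Delta_SF=0$ for every smooth $F$. Hence $V_i'(0)=0$ by (19), $\sum_iV_i''(0)=0$, and $\mathcal S_0=0$.

Apply (18) to $u_t^i$, differentiate twice at the equality point $t=0$, and sum over $i$. This gives

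$$
\mathcal S_m(u)\ge\lambda_*\mathcal S_k(u). \tag{20}
$$

We now compute $\mathcal S_j$. Expand $u=r^{j-d/2}\sum_Hw_H(\log r)H(\theta)$ in an orthonormal basis of spherical harmonics. By (2) and Plancherel's theorem,

$$
\|u\|_j^2=\sum_H\int_{\mathbb R}M_j(\ell,\tau)|\hat w_H|^2\,d\tau,\qquad M_j(\ell,\tau)=\prod_{l=0}^{j-1}\Big(\big(\ell+\tfrac d2-j+2l\big)^2+\tau^2\Big).
$$

On $S$ we have $\theta_iH=H_i^++H_i^-$, where $H_i^\pm$ has degree $\ell\pm1$ and $H_i^-=\partial_iH/(2\ell+d-2)$ (the radial case $\ell=0$ contributes nothing below). Hence

$$
X_iH=\partial_iH-\ell\theta_iH=-\ell H_i^++(\ell+d-2)H_i^- .
$$

Moreover $\sum_i\int_S(H_i^-)^2=\ell/(2\ell+d-2)=1-\sum_i\int_S(H_i^+)^2$.

For $u\in C_c^\infty(\mathbb R^d\setminus\{0\})$ we have $\mathcal S_j(u)=\sum_i\|X_iu\|_j^2+\int\nabla^j\Delta_Su\cdot\nabla^ju$. Different harmonics do not interact, by rotation invariance. We obtain

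$$
-\mathcal S_j(u)=\sum_{H:\ \ell\ge1}\ell(\ell+d-2)\int_{\mathbb R}K_j(\ell,\tau)|\hat w_H|^2\,d\tau, \tag{21}
$$

where

$$
K_j(\ell,\tau)=M_j(\ell,\tau)-\frac{\ell\,M_j(\ell+1,\tau)+(\ell+d-2)\,M_j(\ell-1,\tau)}{2\ell+d-2}.
$$

The symbols $K_j$ needed below are positive by Lemma 11 in Appendix B, and (21) extends to $H^m$ by density.

In case (a), (20) reads $\mathcal S_m(u)\ge0$. Since $K_m>0$, every $w_H$ with $\ell\ge1$ vanishes, and $u$ is radial.

In case (b), let $v=(\theta_i\partial_ju-\theta_j\partial_iu)_{i<j}$. Its components lie in $H^1(\mathbb R^d)$ and vanish outside $A$. Lemma 11 gives $K_1=d-3$ and $K_2\ge(2d-10)M_1$. The fields $x_i\partial_j-x_j\partial_i$ preserve the degree of a harmonic, and their squares sum to $\Delta_S$. So (21) yields

$$
-\mathcal S_1(u)=(d-3)\|v\|_0^2,\qquad-\mathcal S_2(u)\ge(2d-10)\|v\|_1^2 .
$$

Let $\mu_1<\mu_2$ be the first two Dirichlet eigenvalues of $-\Delta$ in $B$. The Faber–Krahn inequality gives $\|v\|_1^2\ge\mu_1\|v\|_0^2$. The buckling load of the ball is $\mu_2$, so $\lambda_*\le\mu_2\le(1+4/d)\mu_1$ by the Payne–Pólya–Weinberger inequality [PPW, T]. If $v\ne0$, then (20) forces

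$$
2d-10\le(d-3)(1+4/d),
$$

that is, $d^2-11d+12\le0$. This is false for $d\ge10$. Hence $v=0$, and $u$ is radial. ∎

## 6. Solving the radial problem

**Proposition 9.** *In cases (a) and (b), every radial optimal function is a multiple of $U$.*

*Proof.* The profile of $u$ is $C^{m-1}$ on $(0,\infty)$. Let $O$ be the open set of radii at which $(u,\dots,u^{(m-1)})\ne0$. The corresponding union of shells agrees with $\{u\ne0\}$ up to a null set. The restriction of $u$ to each shell, extended by zero, lies in $H^m(\mathbb R^d)$. If there were several shells, summing (18) over them would contradict optimality. Hence $O=(r_1,r_2)$, with $r_2^d-r_1^d=1$.

If $r_1=0$, then $u\in H_0^m(B)$, and $u$ is a multiple of $U$ by simplicity. Suppose that $r_1>0$. The map $r\mapsto\tilde r=(r^d-r_1^d)^{1/d}$ sends $(r_1,r_2)$ onto $(0,1)$ and preserves the measure $r^{d-1}dr$.

In case (a), put $G=r^m(-D)^mu$. Then $\|u\|_m^2=|S|\int G^2r^{d-1}dr$, and

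$$
u(r)=\frac{2^{1-m}}{(m-1)!}\int_r^{r_2}\rho^{m-d}\Big(1-\frac{r^2}{\rho^2}\Big)^{m-1}G(\rho)\,\rho^{d-1}d\rho .
$$

Define $\tilde u\in H_0^m(B)$ by the same formula on $(0,1)$, with $\tilde G(\tilde\rho)=|G(\rho)|$. It satisfies $\|\tilde u\|_m=\|u\|_m$. For $r<\rho$ we have $\tilde\rho<\rho$ and $\tilde r/\tilde\rho<r/\rho$. Since $m<d$, the kernel increases strictly. Hence $\|\tilde u\|_0>\|u\|_0$, contradicting optimality.

In case (b), regard $F=r^{d-1}u'$ as a function of $s=r^d$. It belongs to $H_0^1(r_1^d,r_2^d)$. Up to fixed constants,

$$
\|u\|_2^2=\int F'(s)^2\,ds,\qquad\|u\|_1^2=\int F(s)^2s^{2/d-2}\,ds .
$$

Translating $F$ to $(0,1)$ defines a radial function in $H_0^2(B)$. The first integral is unchanged and the second increases strictly, again a contradiction. ∎

## 7. Proof of the main results and final remarks

*Proof of Theorem 1.* There is nothing to prove if $\mathcal A(\Omega)=0$. If the theorem fails, there are sets $\Omega_n$ with

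$$
|\Omega_n|=|B|,\qquad0<\mathcal A(\Omega_n)\to0,\qquad\lambda(\Omega_n)<\lambda_B+\mathcal A(\Omega_n)^2/n .
$$

Translate them so that $|\Omega_n\triangle B|\to0$. Choose $u_n\in\mathcal H^m(\Omega_n)$ with $\|u_n\|_k=\|U\|_k$ and $E(u_n)\le C\mathcal A(\Omega_n)^2/n$.

The sequence $u_n$ is bounded in $H^m$, by Poincaré's inequality on sets of given measure. As in (9), it tends to $0$ in $H^{m-1}(\mathbb R^d\setminus\overline B)$. A subsequence therefore converges in $H^{m-1}$ to some $u\in H_0^m(B)$ with $\|u\|_k=\|U\|_k$ and $E(u)\le0$. Up to sign, $u=U$. Then $\|u_n\|_m\to\|U\|_m$, so the convergence holds in $H^m$.

Let $a_n$ maximise $a\mapsto\int u_n(x+a)U(x)\,dx$. Then $a_n\to0$, and $u_n(\cdot+a_n)$ is orthogonal to every $\partial_iU$. Translate by $a_n$ and multiply by a constant tending to $1$, so that $u_n-U\perp\mathcal N$. Proposition 7 and (6) now give

$$
E(u_n)\ge c\,|\Omega_n\triangle B|^2\ge c'\mathcal A(\Omega_n)^2,
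$$

a contradiction.

For sharpness, take $\Omega_t=e^{tM}B$, with $M\ne0$ symmetric and trace-free. Then $\mathcal A(\Omega_t)\ge c|t|$ for small $t$. The quotient of $U(e^{-tM}x)$ is smooth in $t$. Its derivative at $0$ is a rotation invariant linear function of $M$, so it vanishes. Hence $\lambda(\Omega_t)\le\lambda_B+Ct^2$. ∎

*Proof of Theorem 2.* By Propositions 8 and 9, the optimal functions are the translates of the nonzero multiples of $U$. In particular $\lambda_*=\lambda_B$.

Suppose that $|\Omega_n|=|B|$ and $\lambda(\Omega_n)\to\lambda_B$. By Lemma 10, after translations and along a subsequence, some functions in $\mathcal H^m(\Omega_n)$ converge in $L^2$ to $U$. Since $U>0$ in $B$, we get $|B\setminus\Omega_n|\to0$, so $\mathcal A(\Omega_n)\to0$.

Thus $\lambda(\Omega)-\lambda_B$ has a positive lower bound on the sets with $\mathcal A(\Omega)\ge\delta$. As $\mathcal A\le2$, Theorem 1 completes the proof. ∎

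*Proof of Corollary 3.* Theorem 2 covers the vibrating plate for $d\ge5$ and the buckling load for $d\ge10$. For the remaining dimensions, let $\mu_1(\Omega)$ be the first Dirichlet eigenvalue of $-\Delta$. We use three known results, valid for open sets with $|\Omega|=|B|$.

- For $d=4$, the plate eigenvalue is at least $\lambda_B\,(\mu_1(\Omega)/\mu_1(B))^2$ [S, Theorem 1.1].
- For $2\le d\le47$, the buckling load is at least $\lambda_B\,\mu_1(\Omega)/\mu_1(B)$ [DSZ2, Theorem 1.1].
- In every dimension, $\mu_1(\Omega)\ge\mu_1(B)+c\,\mathcal A(\Omega)^2$ [BDV].

Together they give (1). ∎

The proof of Theorem 2 uses assumptions (a) and (b) only to identify the optimal functions. So, for every $(m,k,d)$, the Conjecture is equivalent to the qualitative statement that the optimal functions are the translates of the nonzero multiples of $U$. For $m=1$ this statement is the equality case of the Faber–Krahn inequality. In that case the argument gives a proof of the theorem of [BDV] without any regularity theory.

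Proposition 7 also bounds $\|u-U\|^2_{H^{m-1}}$ by the deficit. This is a higher order, local analogue of the eigenfunction estimate of [AKN].

The method of Section 5 does not reach $d\le2m$. For $m\ge2$ in that range, $K_m(\ell,0)$ is negative for large $\ell$, and a different global argument is needed.

## Appendix A. Minimising sequences

**Lemma 10.** *Let $u_n\in H^m(\mathbb R^d)$ satisfy $|\{u_n\ne0\}|\le|B|$, $\|u_n\|_k=1$ and $\|u_n\|_m^2\to\lambda_*$. After translations, a subsequence converges in $H^k$ to an optimal function.*

*Proof.* Poincaré's inequality shows that $\lambda_*>0$ and that $u_n$ is bounded in $H^m$. By interpolation, $\|u_n\|_0$ is bounded below. By Hölder's inequality, so is $\|u_n\|_{L^q}$ for $q>2$. The non-vanishing lemma of Lions [Li, Lemma I.1] then gives translations along which a subsequence converges weakly and a.e. to some $u\ne0$.

Choose $R_0$ with $v_0=|\{u\ne0\}\cap B_{R_0}|>0$. For $R\ge\max(R_0,1)$, take smooth functions with $\zeta_1^2+\zeta_2^2=1$, where $\zeta_1=1$ on $B_R$ and $\zeta_1=0$ outside $B_{2R}$. We may assume that their derivatives of orders $1,\dots,m$ are $O(1/R)$. Then

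$$
\|\zeta_1u_n\|_j^2+\|\zeta_2u_n\|_j^2=\|u_n\|_j^2+O(1/R)\qquad(j\le m).
$$

By Fatou's lemma, $|\{\zeta_2u_n\ne0\}|\le|B|-v_0/2$ for large $n$. Applying (18) to both pieces gives $\limsup_n\|\zeta_2u_n\|_k^2\le C/R$. With Rellich's theorem and Poincaré's inequality, this gives $u_n\to u$ in $H^k$.

Hence $\|u\|_k=1$, $\|u\|_m^2\le\lambda_*$ and $|\{u\ne0\}|\le|B|$. By (18), $u$ is optimal. ∎

## Appendix B. The symbols $K_j$

**Lemma 11.** *Let $\ell\ge1$ and $\tau\in\mathbb R$. Then $K_1=d-3$ and $K_2\ge(2d-10)M_1$. If $m\ge2$ and $d\ge2m+1$, then $K_m>0$.*

*Proof.* Put

$$
\nu=\tfrac d2-1,\qquad x=\ell+\nu,\qquad\varrho=x^2+\tau^2,\qquad F(s)=(x+s)^2+\tau^2 .
$$

For any $m\ge1$, let $J=\{2-m,4-m,\dots,m-2\}$, which has $m-1$ elements, and put $P=\prod_{s\in J}F(s)$. Then

$$
M_m(\ell,\tau)=F(1-m)F(3-m)\cdots F(m-1),\qquad M_m(\ell\pm1,\tau)=P\,F(\pm m).
$$

It follows that

$$
K_m=M_m-P\,(\varrho+m^2-2\nu m). \tag{22}
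$$

For $m=1$ we have $M_1=\varrho$ and $K_1=2\nu-1=d-3$. For $m=2$ we have $P=\varrho$ and $M_2=(\varrho+1)^2-4x^2$. Hence

$$
K_2=(4\nu-2)\varrho+1-4x^2\ge(2d-10)\varrho .
$$

Now let $m\ge2$ and $d\ge2m+1$. Then $\nu\ge m-\frac12$ and $x\ge m+\frac12$. By (22), it suffices to prove that $M_m/P>\varrho-m(m-1)$. We use the identities

$$
F(s-1)F(s+1)=(F(s)-1)^2+4\tau^2,\qquad F(s)F(-s)=(\varrho-s^2)^2+4\tau^2s^2 .
$$

Since $M_m^2=F(1-m)F(m-1)\prod_{s\in J}F(s-1)F(s+1)$, and $F>1$ on $J$, they give

$$
\frac{M_m}P\ge\big(\varrho-(m-1)^2\big)\prod_{s\in J}\Big(1-\frac1{F(s)}\Big)\ge\big(\varrho-(m-1)^2\big)\Big(1-\sum_{s\in J}\frac1{F(s)}\Big).
$$

The second identity also gives

$$
\frac1{F(s)}+\frac1{F(-s)}\le\frac{2(\varrho+s^2)}{(\varrho-s^2)^2}=\frac1{(\sqrt\varrho+s)^2}+\frac1{(\sqrt\varrho-s)^2}.
$$

By the symmetry of $J$ and strict convexity,

$$
\sum_{s\in J}\frac1{F(s)}\le\sum_{s\in J}\frac1{(\sqrt\varrho+s)^2}<\frac12\int_{1-m}^{m-1}\frac{ds}{(\sqrt\varrho+s)^2}=\frac{m-1}{\varrho-(m-1)^2}.
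$$

Therefore $M_m/P>\varrho-(m-1)^2-(m-1)=\varrho-m(m-1)$. ∎
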